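\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\score}{\operatorname{sc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\smin}{s_{\min}}

\begin{document}

\title{Ginibre universality of large dimensional\\ Chatterjee's rank correlation matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
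\maketitle

\begin{abstract}
Chatterjee's rank correlation matrix is not symmetric, and its existing spectral theory concerns symmetrized versions. This paper determines the behavior of its own complex eigenvalues, for independent continuous coordinates and dimension proportional to the sample size. We prove the circular law. We further show that, at every point of the bulk and of the edge, the eigenvalue statistics on the scale of the mean spacing are those of the real Ginibre ensemble. After the identity is subtracted, the spectral radius has Gumbel fluctuations and the smallest singular value follows Edelman's law. As applications, we calibrate a spectral radius test of complete independence and prove the asymptotic independence of two test statistics conjectured by Dong, Han, and Yao.
\end{abstract}

\section{Introduction}

Consider $n$ observations of a random vector in $\R^p$, and write $X_{iu}$ for coordinate $u\in[p]:=\{1,\dots,p\}$ of observation $i\in[n]$. We work under the null model of mutually independent continuous coordinates, whose marginal laws are otherwise arbitrary. The dimension grows with the sample size:
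\begin{equation}\label{regime}
p=p(n),\qquad n\to\infty,\qquad p/n\to\gamma\in(0,\infty).
\end{equation}

\subsection{Chatterjee's rank correlation matrix}

Let $R_u(i)$ be the rank of $X_{iu}$ among $X_{1u},\dots,X_{nu}$. Applying the coefficient of Chatterjee \cite{Cha} to each ordered pair of coordinates gives the $p\times p$ matrix $\Xi_n$ with unit diagonal and
\[
\Xi_{uv}=1-\frac3{n^2-1}\sum_{k=1}^{n-1}\big|R_vR_u^{-1}(k+1)-R_vR_u^{-1}(k)\big|,\qquad u\ne v .
\]
The entry $\Xi_{uv}$ measures how close coordinate $v$ is to being a function of coordinate $u$. Hence $\Xi_n$ is not symmetric, and its eigenvalues are complex.

Under the null model the off-diagonal entries have mean zero and a variance $\sigma_n^2$ computed by Zhang \cite{Z1}. We standardize accordingly:
\[
Y=\frac{\Xi_n-I_p}{\sigma_n\sqrt p},\qquad
\sigma_n^2=\frac{(n-2)(4n-7)}{10(n-1)^2(n+1)}=\frac2{5n}+O(n^{-2}).
\]

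\subsection{Motivation}

Dong, Han, and Yao \cite{DHY} began the spectral analysis of $\Xi_n$ through two symmetric matrices,
\[
\Phi_n=(\Xi_n+\Xi_n^\top)/2,\qquad \Psi_n=(\Xi_n-I_p)(\Xi_n-I_p)^\top .
\]
They proved a semicircle law for $\Phi_n$, a Marchenko--Pastur law for $\Psi_n$, and central limit theorems for traces of powers. In \cite{DHY2} they obtained semicircle laws for other consistent rank correlations. These results do not locate the eigenvalues of $\Xi_n$ itself. The spectrum of a non-normal matrix can be changed completely by a perturbation that no fixed moment detects, and one must control the smallest singular values of the shifts $Y-z$.

For matrices with independent entries, the circular law is due to Girko \cite{Gir}, Bai \cite{Bai}, and, in its final form, Tao and Vu \cite{TV1}. Universality of local statistics was proved under four matching moments in \cite{TV2}. That condition was removed at the edge in \cite{CES} and in the bulk in \cite{MO,Osm,DY}. Cipolloni, Erd\H os, and Xu \cite{CEX} proved universality of the Gumbel law for the spectral radius. Circular laws are also known under some forms of dependence, such as fully exchangeable entries \cite{ACW} and spatially decaying correlations \cite{AK}.

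The matrix $Y$ belongs to none of these classes. Its entries are discrete, and each of its rows depends on all $p$ rankings. It is also not evident that the spacings of its eigenvalues should be universal. When $p$ is proportional to $n$, the dependence along triangles and four-cycles enters a comparison with the Gaussian ensemble at order one. We show that it nevertheless disappears from the limit.

\subsection{Main results}

For a $p\times p$ matrix $M$, let $\lambda_i(M)$ be its eigenvalues, $\rho(M)$ its spectral radius, and $\smin(M)=s_1(M)\le\dots\le s_p(M)$ its singular values. Let $W$ be a real Ginibre matrix, with independent $\mathcal N(0,1/p)$ entries. The following assumption and \eqref{regime} are in force throughout.

\begin{assumption}
The observations are independent copies of a vector whose $p$ coordinates are mutually independent and have continuous distribution functions.
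\end{assumption}

Our first theorem gives the limiting spectral distribution.

\begin{theorem}[Circular law for $\Xi_n$]\label{thm:circ}
The measure $p^{-1}\sum_i\delta_{\lambda_i(\Xi_n)}$ converges weakly, in probability, to the uniform distribution on the disc $\{z\in\C:|z-1|\le\sqrt{2\gamma/5}\}$.
\end{theorem}

It is a consequence of the next theorem, which resolves individual eigenvalues.

\begin{theorem}[Local Ginibre statistics]\label{thm:local}
There is an absolute constant $c>0$ with the following property. Fix real $\phi_1,\dots,\phi_r\in C_c^\infty(\C)$ and a smooth $f:\R^r\to\R$ that is bounded together with each of its derivatives. Put $S_j(M)=\sum_i\phi_j\big(\sqrt p\,(\lambda_i(M)-z_0)\big)$. Then
\[
\sup_{|z_0|\le1}\big|\E f\big(S_1(Y),\dots,S_r(Y)\big)-\E f\big(S_1(W),\dots,S_r(W)\big)\big|=O(p^{-c}).
\]
\end{theorem}

Thus the point process $\{\sqrt p\,(\lambda_i(Y)-z_0)\}$ has the same weak limits as its Ginibre counterpart. Borodin and Sinclair \cite{BS} computed these limits in the bulk and at the edge, both on and off the real axis.

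The last two theorems concern the extremes of the spectrum.

\begin{theorem}[Gumbel law for the spectral radius]\label{thm:gumbel}
Let $b_p=\log p-2\log\log p-\log(2\pi)$ and
\[
Q_\rho=\sqrt{4pb_p}\,\Big(\sqrt{\tfrac{5n}{2p}}\;\rho(\Xi_n-I_p)-1-\sqrt{\tfrac{b_p}{4p}}\Big).
\]
Then $\P(Q_\rho\le x)\to\exp(-\tfrac12e^{-x})$ for every $x\in\R$.
\end{theorem}

\begin{theorem}[Hard edge of $\Psi_n$]\label{thm:hard}
For every $x\ge0$,
\[
\P\big(\tfrac52\,np\,\lambda_{\min}(\Psi_n)>x\big)\to e^{-x/2-\sqrt x}.
\]
\end{theorem}

The global laws in \cite{DHY} hold almost surely. Our error probabilities are not summable, so we do not obtain that mode of convergence in Theorem \ref{thm:circ}.

\section{Technical tools and proof strategy}\label{sec:tools}

This section states the tools, whose proofs are in Section \ref{sec:aux}, and explains how they fit together. Take $W$ independent of $Y$ and set
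\[
M_t=tY+\sqrt{1-t^2}\,W,\qquad 0\le t\le1 .
\]
All estimates are uniform in $t$. Constants $C$ may depend on $\gamma$ and on any parameter that is fixed as $n\to\infty$. An event has \emph{overwhelming probability} if its complement has probability $O(p^{-N})$ for every $N$. We write $X\prec X'$ if, for each $\varepsilon>0$, the bound $|X|\le p^\varepsilon X'$ holds with overwhelming probability. For polynomially bounded quantities such bounds pass to expectations, up to an error $O(p^{-N})$.

For an edge $e=(u,v)\in[p]^2$, let $E_e$ be the corresponding matrix unit and $\partial_e$ the derivative in that entry. For $\ee=(e_1,\dots,e_k)$ put $|\ee|=k$ and $\partial_\ee=\partial_{e_1}\cdots\partial_{e_k}$.

\subsection{Rankings and random permutations}\label{sec:perm}

The rankings $R_1,\dots,R_p$ are independent uniform permutations. For $u\neq v$,
\begin{equation}\label{rep}
Y_{uv}=\sum_{i<j}A\big(R_u(i),R_u(j)\big)\,B\big(R_v(i),R_v(j)\big),
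\end{equation}
where
\[
A(k,l)=\mathbf 1\{|k-l|=1\},\qquad B(k,l)=\frac{n+1-3|k-l|}{(n^2-1)\sigma_n\sqrt p}.
\]
We have $|B|\le C/p$ and $\sum_{k<l}B(k,l)=0$.

A function of the rankings is \emph{centered in $u$} if its expectation over $R_u$ alone vanishes. Thus $Y_{uv}$ is centered in $u$ and in $v$. A function is \emph{local} if it can be evaluated by a bounded number of queries of the form $R_u(i)$ or $R_u^{-1}(k)$, where each query may depend on the earlier answers.

A \emph{pattern} is an injection $\alpha:I\to[n]$, where $I\subset[n]$ is nonempty and has bounded size. We write $R\supset\alpha$ if the permutation $R$ extends $\alpha$. Define $R^\alpha$ by running through $i\in I$ in increasing order and exchanging the current value at $i$ with the value $\alpha(i)$. Couplings of this kind go back to Bolthausen \cite{Bol}. Let $D^{v,\alpha}$ be the change in $Y$ when $R_v$ is replaced by $R_v^\alpha$. It is supported on row $v$ and column $v$.

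\begin{lemma}\label{lem:coupling}
The permutation $R_v^\alpha$ is uniform among the extensions of $\alpha$. If $e$ joins $v$ and $y\neq v$, in either direction, then $D_e^{v,\alpha}$ is a local function of $(R_v,R_y)$, is bounded by $C/p$, and is centered in $y$.
\end{lemma}

Let $\mathcal D_m$ be the set of linear combinations, with coefficients in $[-m,m]$, of at most $m$ matrices of the form $p^{-1}E_e$ or $D^{v,\alpha}$ with $|I|\le m$. A smooth function $F$ of a real $p\times p$ matrix is \emph{tame} if two conditions hold. First, its partial derivatives of order $k\ge0$ are bounded everywhere by $p^{C_k}$. Second, there is a constant $C_0$ such that for all fixed $k,l,m$,
\begin{equation}\label{tame}
\max_{|\ee|=k}\ \sup_{D,D_1,\dots,D_l\in\mathcal D_m}\big|\nabla^l\partial_\ee F(M_t+D)[D_1,\dots,D_l]\big|\prec p^{C_0+k/100-l/5}.
\end{equation}
Let $\kappa(e_1,\dots,e_k)$ be the joint cumulant of $Y_{e_1},\dots,Y_{e_k}$.

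\begin{proposition}[Truncated cumulant expansion]\label{prop:exp}
Let $F$ be tame and $N>0$. The following hold for every sufficiently large fixed $K$.
\begin{enumerate}
\item[(i)] If $g$ is local, $|g|\le1$, and $g$ is centered in each of $d$ vertices, then
\[
|\E[gF(M_t)]|\le C\sum_{k<K}p^{-d/4-k/16}\max_{|\ee|=k}\E|\partial_\ee F(M_t)|+Cp^{-N}.
\]
\item[(ii)] For every edge $e$,
\[
\E[Y_eF(M_t)]=\sum_{k=1}^{K-1}\frac{t^k}{k!}\sum_{|\ee|=k}\kappa(e,\ee)\,\E\partial_\ee F(M_t)+O(p^{-N}).
\]
\end{enumerate}
\end{proposition}

Let $\kappa^\circ$ be $\kappa$ minus the corresponding cumulant of $W$.

\begin{proposition}[Size of the cumulants]\label{prop:cum}
For every fixed $k\ge1$,
\[
\sum_e\sum_{|\ee|=k}|\kappa^\circ(e,\ee)|\le C\,(1\wedge p^{2-k/16}).
\]
\end{proposition}

The two propositions give an approximate Gaussian integration by parts and a comparison inequality.

\begin{corollary}\label{cor}
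Let $F_1,\dots,F_p$ be tame with uniform constants, and evaluate them at $M=M_t$. Given $N$, for all large fixed $K$ and every row $a$,
\begin{equation}\label{stein}
\sum_b\Big|\E[M_{ab}F_b]-\frac1p\E\partial_{ab}F_b\Big|
\le C\sum_{k=1}^{K}(p^{-1}\wedge p^{1-k/16})\max_{b,\,|\ee|=k}\E|\partial_\ee F_b|+Cp^{-N}.
\end{equation}
The same holds for columns. If $F$ is tame with $C_0=0$, then
\begin{equation}\label{comp}
|\E F(Y)-\E F(W)|\le C\sup_t\max_{2\le|\ee|\le60}|\E\partial_\ee F(M_t)|+C/p .
\end{equation}
\end{corollary}

\subsection{Resolvents and microscopic statistics}\label{sec:res}

Following Girko, we set, for $z\in\C$ and $\eta>0$,
\[
\mathcal H(M)=\begin{pmatrix}0&M\\M^*&0\end{pmatrix},\qquad
G(z,\eta)=\big(\mathcal H(M-z)-\ii\eta\big)^{-1},\qquad |G|=(G^*G)^{1/2}.
\]
For $a\in[p]$ write $\hat a=a+p$. With $s_i=s_i(M-z)$, define
\[
U(z,\eta)=\sum_i\log(s_i^2+\eta^2),\qquad
\mathcal N(z,\eta)=\sum_i\frac{\eta^2}{s_i^2+\eta^2}=\frac\eta2\Im\tr G,\qquad
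\mathfrak m(z,\eta)=\frac1p\sum_{a\le p}G_{\hat aa}.
\]
Unless stated otherwise, these are evaluated at $M=M_t$.

Let $\Lambda_m(z,\eta)$ be the maximum of $x^\top|G|x$ over two kinds of vectors $x\in\R^{2p}$. The first are the coordinate vectors. The second are the vectors $p^{1/4}\delta$, where $\delta$ is row $v$ or column $v$ of some $D^{v,\alpha}$ with $|I|\le m$, placed in either half of $\R^{2p}$.

\begin{lemma}\label{lem:deriv}
Suppose that $\Lambda_m(z,\eta)\prec\lambda$ for every $m$, where $1\le\lambda\le p^{1/100}$. For $F=U$ or $F=\mathcal N$ and $k+l\ge1$, the left side of \eqref{tame} is $\prec\lambda^{k+l}p^{-l/4}$. For an entry of $G$ and $k+l\geq 0$, it is $\prec\lambda^{k+l+1}p^{-l/4}$. These bounds persist if some of the directions $E_e$ are replaced by $\ii E_e$.
\end{lemma}

\begin{proposition}[Resolvent bounds]\label{prop:res}
For every fixed $m$, simultaneously for $|z|\le p^2$ and $0<\eta\le1$,
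\begin{equation}\label{Lambda}
\Lambda_m(z,\eta)\prec1+(p\eta)^{-1}.
\end{equation}
Moreover, fix $\varepsilon>0$, let $p^{-1+\varepsilon}\le\eta\le1$, and put $\psi=\eta^{1/3}+(p\eta)^{-1/120}$. Then
\begin{equation}\label{weaklaw}
\max_a\Im G_{aa}\prec\psi\quad\text{if }1\le|z|\le p^2,
\qquad |\mathfrak m+\bar z|\prec\psi\quad\text{if }|z|\le1+Cp^{-1/2}.
\end{equation}
\end{proposition}

Let $0<\varepsilon_0\le1/200$. A \emph{microscopic statistic} at $z_0$ is a finite sum
\[
L=\sum_j\int\chi_j(\zeta)\,U(z_0+p^{-1/2}\zeta,\eta_j)\,d^2\zeta,
\]
where the $\chi_j\in C_c^\infty(\C)$ are real and fixed, $\sum_j\int\chi_j=0$, and $p^{-1-\varepsilon_0}\le\eta_j\le p^{-1+\varepsilon_0}$.

\begin{proposition}[Vanishing of averaged derivatives]\label{prop:vanish}
There are absolute constants $\varepsilon_0,c>0$ such that the following holds uniformly in $|z_0|\le1$. Let $F=f(L_1,\dots,L_r)$, where the $L_i$ are microscopic statistics at $z_0$, and $f$ is real with derivatives of order $k\ge0$ bounded by $C_kp^{k\varepsilon_0}$. Then
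\[
\max_{1\le|\ee|\le60}|\E\partial_\ee F(M_t)|\le Cp^{-c},\qquad |\E F(Y)-\E F(W)|\le Cp^{-c}.
\]
The same holds if every $L_i$ has the form $U(0,\eta)-U(0,\eta')$ with $\eta,\eta'\in[p^{-1-\varepsilon_0},p^{-1+\varepsilon_0}]$.
\end{proposition}

\subsection{Preliminary results on the real Ginibre ensemble}\label{sec:gin}

We use the following known facts. Let $N_z$ be a Poisson variable with mean $p|z|^2$.

\begin{proposition}\label{prop:gin}
\begin{enumerate}
\item[(i)] \cite{Ed2,EKS} The non-real eigenvalues of $W$ have intensity at most $(p/\pi)\P(N_z\le p-2)$ at $z$. The real eigenvalues have intensity at most $C\sqrt p$ on $\R$.
\item[(ii)] \cite{BS,Sin} For fixed non-real $z_0$ with $|z_0|<1$, the process $\{\sqrt p(\lambda_i(W)-z_0)\}$ converges to the determinantal process with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$.
\item[(iii)] \cite{RS} Let $r_p(x)=1+\sqrt{b_p/(4p)}+x/\sqrt{4pb_p}$. Then $\P(\rho(W)\le r_p(x))\to\exp(-\frac12e^{-x})$. The real eigenvalues of $W$ have modulus at most $1+O_{\P}(p^{-1/2})$.
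\item[(iv)] \cite{Ed1,Sza} We have $\P(p^2\smin(W)^2>x)\to e^{-x/2-\sqrt x}$ and $\P(s_k(W)\le s)\le(\sqrt{2e}\,ps/k)^{k^2}$.
\end{enumerate}
\end{proposition}

The extreme eigenvalues lie in the region
\begin{equation}\label{annulus}
|z|^2=1+(1+o(1))\sqrt{(\log p)/p}.
\end{equation}
There, with $\delta=|z|^2-1$,
\begin{equation}\label{chernoff}
\P(N_z\le p)+\log(1+\delta)\,\E(p-N_z)_+\le 2\,\E(1+\delta)^{p-N_z}=2e^{p\log(1+\delta)-p\delta}=p^{-1/2+o(1)}.
\end{equation}

We also need two small ball estimates. The first follows the argument of \cite{SST}. For complex Ginibre matrices, a sharper form of the second is in \cite{CESX}.

\begin{lemma}\label{lem:small}
For all $z\in\C$ and $s>0$, we have $\P(\smin(W-z)\le s)\le Cps$. For non-real $z$ satisfying \eqref{annulus},
\[
\P\big(\smin(W-z)\le2p^{-9/10}\big)\le p^{-11/20+o(1)}\Big(1+\frac1{\sqrt p\,|\Im z|}\Big).
\]
\end{lemma}

\subsection{Proof strategy}

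We compare $Y$ directly with $W$ along $M_t$. Cumulant expansions are a standard tool for resolvents \cite{KKP,HKR,EKS2}, but two obstacles arise here.

The first is truncation. Conditioning a ranking on a pattern changes about $p$ entries by about $1/p$ each, so taking absolute values gives no decay in the order of the expansion. Proposition \ref{prop:exp} obtains decay by counting the vertices in which the current term is centered. It requires resolvent bounds in the random directions $D^{v,\alpha}$, and it also returns stronger bounds of the same kind. We can therefore proceed by induction over the scale $\eta$, as in \cite{BK}.

The second obstacle is that Proposition \ref{prop:cum} gives only $O(1)$ at low orders. The right side of \eqref{comp} must be made small through the averaged derivatives. As an example, take $z_0=0$. Multiplying the first row of $M$ by a constant shifts $U$ by an amount that is almost independent of $\zeta$, and this leaves a microscopic statistic almost unchanged. Hence $\sum_bM_{1b}\partial_{1b}F\approx0$. By \eqref{stein} and exchangeability, $\E\partial_{12}^2F\approx0$. Proposition \ref{prop:vanish} combines such identities with orthogonal invariance to treat all derivatives. For Hermitian models, Bourgade and Huang \cite{BH} have shown that identities of this type (loop equations) characterize the limiting processes. We use them only to cancel terms in a comparison.

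It remains to remove the regularization $\eta$. In Theorem \ref{thm:local} this is done by subharmonicity. In Theorem \ref{thm:gumbel} we compare pseudospectra and return to eigenvalues by the maximum principle.

\section{Applications to testing complete independence}

Theorem \ref{thm:gumbel} calibrates a largest-root test based on $\Xi_n$, as the Tracy--Widom law of Bao \cite{Bao} does for Kendall's tau.

We also settle a question about the two sum statistics used in \cite{DHY},
\[
Q_{\xi,2}=\frac{5n}{\sqrt8\,p}\sum_{u\ne v}(\Xi_{uv}^2-\sigma_n^2),\qquad
T_\tau=\frac{9n}{4p}\sum_{u<v}W_{\tau,uv}.
\]
The second is due to Leung and Drton \cite{LD}. In it, $W_{\tau,uv}$ is the average of $h_{ij}h_{kl}$ over disjoint pairs $\{i,j\},\{k,l\}\subset[n]$, where $h_{ij}=\operatorname{sign}\{(X_{iu}-X_{ju})(X_{iv}-X_{jv})\}$. Remark 3.1 of \cite{DHY} conjectures that the two statistics are asymptotically independent under the null hypothesis.

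\begin{proposition}\label{prop:test}
Fix a level $\alpha\in(0,1)$. The following hold uniformly over null distributions with continuous margins.
\begin{enumerate}
\item[(i)] The test that rejects when $Q_\rho>-\log\{-2\log(1-\alpha)\}$ has asymptotic size $\alpha$.
\item[(ii)] $(Q_{\xi,2},T_\tau)\Rightarrow\mathcal N_2(0,I_2)$. Hence the Bonferroni test that rejects when either statistic exceeds the upper $\alpha/2$ normal quantile has asymptotic size $\alpha-\alpha^2/4$.
\end{enumerate}
\end{proposition}

\section{Proof of main theorems}

\subsection{Proof of Theorem \ref{thm:local}}

Take $\varepsilon_0$ from Proposition \ref{prop:vanish} and let $\eta=p^{-1-\varepsilon_0}$. Write $U_\eta(\zeta)=U(z_0+p^{-1/2}\zeta,\eta)$ and $g=U_\eta-U_0\ge0$. Both $U_0$ and $U_\eta$ are subharmonic; for the latter see \eqref{theta} below. By Green's formula,
\begin{equation}\label{girko}
\sum_i\phi\big(\sqrt p(\lambda_i-z_0)\big)=L_\phi-\frac1{4\pi}\int g\,\Delta\phi,
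\qquad L_\phi:=\frac1{4\pi}\int U_\eta\,\Delta\phi .
\end{equation}
Each $L_\phi$ is a microscopic statistic. Let $\Omega$ be a fixed disc containing the supports of the $\phi_j$. By Proposition \ref{prop:vanish}, it suffices to show, for both $W$ and $Y$, that $\int_\Omega g\le p^{-c}$ with probability $1-O(p^{-c})$.

\paragraph{Step 1: the matrix $W$.}
Let $\mathfrak n(s)$ count the singular values of $W-z$ in $[0,s]$. For $s\ge1/p$, \eqref{Lambda} gives $\mathfrak n(s)\le2\mathcal N(z,s)\prec ps$. For smaller $s$ we use $\mathfrak n(s)\le\mathfrak n(1/p)\mathbf 1\{\smin\le s\}$ and Lemma \ref{lem:small}. Thus $\E\mathfrak n(s)\prec ps$ for $s\ge p^{-10}$, and $\E\mathfrak n(s)\le Cp^2s$ for all $s$. Consequently
\begin{equation}\label{Eg}
\E g(\zeta)=\int_0^\infty\E\mathfrak n(s)\,\frac{2\eta^2\,ds}{s(s^2+\eta^2)}\prec p\eta=p^{-\varepsilon_0},
\end{equation}
and Markov's inequality applies.

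\paragraph{Step 2: transfer of two bounds.}
Let $\chi\in C_c^\infty(\C)$ be nonnegative and equal to one on a neighborhood of $\overline\Omega$. Consider the nonnegative microscopic statistics
\[
T_1=\int\chi\,(U_{2\eta}-U_\eta),\qquad T_2=L_\chi=\frac1{4\pi}\int\chi\,\Delta U_\eta .
\]
For $W$, \eqref{Eg} with $2\eta$ in place of $\eta$ gives $\E T_1\prec p^{-\varepsilon_0}$. Also $\E T_2\le C$, by \eqref{girko}, \eqref{Eg}, and Proposition \ref{prop:gin}(i). Apply Proposition \ref{prop:vanish} to a smooth cutoff function of $(p^{\varepsilon_0/2}T_1,p^{-\varepsilon_0/8}T_2)$. For $Y$ it yields, with probability $1-O(p^{-c})$,
\begin{equation}\label{T12}
T_1\le p^{-\varepsilon_0/2},\qquad T_2\le p^{\varepsilon_0/8}.
\end{equation}

\paragraph{Step 3: the matrix $Y$.}
Assume \eqref{T12}. Cover $\Omega$ by disjoint squares $Q$ of side $h=p^{-\varepsilon_0/8}$, each meeting $\Omega$. Let $J(\zeta)\ge0$ be the mean of $U_\eta$ over the disc of radius $2h$ about $\zeta$, minus $U_\eta(\zeta)$. Then $J$ is the convolution of $\Delta U_\eta$ with a nonnegative kernel of mass $h^2/2$ supported in $\{|\zeta|\le2h\}$. Hence $\sum_Q\int_QJ\le Ch^2T_2$.

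By Markov's inequality on $Q$, each square contains a point $\zeta_Q$ with
\[
J(\zeta_Q)\le3h^{-2}\int_QJ,\qquad
(U_{2\eta}-U_\eta)(\zeta_Q)=\sum_i\log\Big(1+\frac{3\eta^2}{s_i^2+\eta^2}\Big)\le3p^{-\varepsilon_0/4}.
\]
The second bound forces $s_i\ge\eta$ for all $i$. Then $\eta^2/s_i^2\le3\eta^2/(s_i^2+\eta^2)$, so $g(\zeta_Q)\le3p^{-\varepsilon_0/4}$.

The disc of radius $2h$ about $\zeta_Q$ contains $Q$, and the mean of $U_0$ over it is at least $U_0(\zeta_Q)$. Since $g\ge0$, we get $\int_Qg\le4\pi h^2\{J(\zeta_Q)+g(\zeta_Q)\}$. Summing over $Q$ gives
\[
\int_\Omega g\le Ch^2T_2+Cp^{-\varepsilon_0/4}\le Cp^{-\varepsilon_0/8},
\]
which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:circ}}

Since $p\sigma_n^2\to2\gamma/5$, it suffices to prove the circular law on the unit disc for $Y$. Take a nonnegative $\phi\in C_c^\infty(\C)$ with $\int\phi=1$, and put $S(z)=\sum_i\phi(\sqrt p(\lambda_i(Y)-z))$.

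Let $z$ be non-real with $|z|<1$. By Theorem \ref{thm:local} and Proposition \ref{prop:gin}(ii), $S(z)$ converges in law to a variable with mean $1/\pi$ and variance at most $\|\phi\|_2^2$. Hence $\limsup\E(1/\pi-S(z))_+\le\|\phi\|_2$.

For Lipschitz $f:\C\to[0,1]$,
\[
\frac1p\sum_if(\lambda_i(Y))=\int fS+o(1)\ge\frac1\pi\int_{|z|<1}f-\int_{|z|<1}\Big(\frac1\pi-S\Big)_++o(1).
\]
Dilating $\phi$ makes $\|\phi\|_2$ arbitrarily small. The left side is therefore at least $\pi^{-1}\int_{|z|<1}f-o_{\P}(1)$. The same bound for $1-f$ gives the reverse inequality. \qed

\subsection{Proof of Theorem \ref{thm:gumbel}}

For a compact set $\Omega\subset\C$, write $s_\Omega(M)=\min_{z\in\Omega}\smin(M-z)$.

\begin{lemma}[Comparison of pseudospectra]\label{lem:pseudo}
Fix $0<\varepsilon\le1/10$. Let $\Omega\subset\{1\le|z|\le p^2\}$ be deterministic and compact. If $(M,M')$ is $(Y,W)$ or $(W,Y)$, then
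\[
\P\big(s_\Omega(M)\le p^{-1+\varepsilon}\big)\le\P\big(s_\Omega(M')\le p^{-1+3\varepsilon}\big)+o(1).
\]
\end{lemma}

\begin{proof}
Put $\eta=p^{-1+\varepsilon}$ and $\eta'=p^{-1+3\varepsilon}$. Let $\Omega_0\subset\Omega$ be an $\eta$-net with at most $p^7$ points. For a large fixed integer $q$, set
\[
\mathcal M=\sum_{z\in\Omega_0}\big(5\mathcal N(z,\eta)\big)^q,\qquad F=f(\mathcal M),
\]
where $f$ increases smoothly from $0$ on $[0,1/2]$ to $1$ on $[1,\infty)$.

If $s_\Omega\le\eta$, then $\smin\le2\eta$ at some net point, so $F=1$. If $s_\Omega>\eta'$, then on the net
\[
\mathcal N(z,\eta)\le2(\eta/\eta')^2\mathcal N(z,\eta')\prec p^{-\varepsilon}.
\]
For $q>8/\varepsilon$ this gives $F=0$ outside an event of probability $o(1)$. It therefore suffices to prove $\E F(Y)-\E F(W)\to0$.

On the support of the derivatives of $f$ we have $\mathcal M\le1$. There H\"older's inequality gives $\sum_z(5\mathcal N)^{q-j}\le p^{7j/q}$ for $j\le q$. By Lemma \ref{lem:deriv}, $F$ is tame with $C_0=0$ when $q$ is large.

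Each term of a derivative $\partial_\ee\mathcal N$ of positive order contains a factor $\eta(G^2)_{ab}$, and its other factors are entries of $G$. The identity $\eta G^*G=\Im G$ and \eqref{weaklaw} give
\[
\eta|(G^2)_{ab}|\le\max_c\Im G_{cc}\prec p^{-\varepsilon/120}.
\]
Hence $\partial_\ee F\prec p^{7|\ee|/q-\varepsilon/120}$. For large $q$, \eqref{comp} finishes the proof.
\end{proof}

Fix $x$, let $r=r_p(x)$, and let $\Gamma$ be the circle $|z|=r$. We first show that
\begin{equation}\label{avoid}
\P\big(s_\Gamma(W)\le p^{-9/10}\big)\to0 .
\end{equation}
Let $\mathcal A=\{z:||z|-r|\le h\}$ with $h=p^{-0.51}$. Its points satisfy \eqref{annulus}. By Proposition \ref{prop:gin}(i) and \eqref{chernoff}, the expected number of non-real eigenvalues of $W$ in $\mathcal A$ is at most $hp^{1/2+o(1)}\to0$. By Proposition \ref{prop:gin}(iii), with probability tending to one $\mathcal A$ contains no real eigenvalue either.

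When $\mathcal A$ contains no eigenvalue, the function $g(z)=\log_+(2p^{-9/10}\|(W-z)^{-1}\|)$ is subharmonic on it. In that case $\max_\Gamma g\le(\pi h^2)^{-1}\int_{\mathcal A}g$. The first part of Lemma \ref{lem:small} gives
\[
\E g(z)\le C(\log p)\,\P\big(\smin(W-z)\le2p^{-9/10}\big)+Cp^{-9}.
\]
Bound this probability by the second part of Lemma \ref{lem:small} when $|\Im z|\geq p^{-2}$, and by one otherwise. We obtain
\[
h^{-2}\,\E\int_{\mathcal A}g\le h^{-1}p^{-11/20+o(1)}\to0,
\]
which proves \eqref{avoid}.

By \eqref{avoid} and Lemma \ref{lem:pseudo} with $\varepsilon=1/30$, both $Y$ and $W$ satisfy $s_\Gamma>p^{-29/30}$ with probability tending to one. Suppose $M'$ has this property and $\rho(M')<r$. The maximum principle for the resolvent then gives $s_\Omega(M')>p^{-29/30}$ for $\Omega=\{r\le|z|\le p^2\}$. Lemma \ref{lem:pseudo} with $\varepsilon=1/90$ now yields
\[
\P\big(r\le\rho(M)\le p^2\big)\le\P\big(s_\Omega(M')\le p^{-29/30}\big)+o(1)\le\P(\rho(M')\ge r)+o(1)
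\]
for both orders of $Y$ and $W$.

Since $\rho(Y)\le Cp$ and $\P(\rho(W)>p^2)\to0$, we conclude that $\P(\rho(Y)\ge r)-\P(\rho(W)\ge r)\to0$. The theorem follows from Proposition \ref{prop:gin}(iii), because $\sqrt{5n/(2p)}\,\rho(\Xi_n-I_p)=(1+O(1/n))\rho(Y)$. \qed

\subsection{Proof of Theorem \ref{thm:hard}}

For either matrix, put $t_i=(1+p^2s_i^2)^{-1}$ and $\mu=\sum_it_i\delta_{t_i}$, a measure on $[0,1]$. For $y>0$ let
\[
L_y=U(0,\sqrt y/p)-U(0,1/p)=\int\frac{\log(1+(y-1)t)}t\,\mu(dt).
\]
By Proposition \ref{prop:gin}(iv), $\max_kk/(ps_k(W))$ is tight, so each $L_y$ is tight for $W$. By Proposition \ref{prop:vanish}, the finite-dimensional laws of $(L_y)$ for $Y$ and $W$ have the same subsequential limits. In particular, $\mu([0,1])\le2L_2$ is tight for both matrices.

The integrands above span a dense subspace of $C[0,1]$, as one sees by differentiating in $y$ at $y=1$. Thus the laws of $\mu$ for $Y$ and $W$ also have the same subsequential limits. The same is then true of $\sum_i\phi(p^2s_i^2)$, for every continuous $\phi$ with compact support in $[0,\infty)$.

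Approximating $\mathbf 1_{[0,x]}$ from above and below, and using Proposition \ref{prop:gin}(iv), gives
\[
\P(p^2\smin(Y)^2>x)\to e^{-x/2-\sqrt x}.
\]
Finally, $p^2\smin(Y)^2=p\lambda_{\min}(\Psi_n)/\sigma_n^2$. \qed

\subsection{Proof of Proposition \ref{prop:test}}

All three statistics are distribution-free, so (i) follows from Theorem \ref{thm:gumbel}.

For (ii), fix $a,b$ with $a^2+b^2=1$. Then $aQ_{\xi,2}+bT_\tau=p^{-1}\sum_{u<v}H(R_u,R_v)$, where
\[
H(R_1,R_2)=\frac{5an}{\sqrt8}\,(\Xi_{12}^2+\Xi_{21}^2-2\sigma_n^2)+\frac{9bn}4\,W_{\tau,12}.
\]
This kernel is symmetric and depends only on $R_2R_1^{-1}$, so it is centered in each argument. The moments of $\sqrt n\,\Xi_{12}$ are bounded, by \eqref{kappa} below. So are those of $nW_{\tau,12}$, since $W_{\tau,12}$ is a degenerate U-statistic with bounded kernel. Thus $\E H^4\le C$.

Let $\tau_{12}$ be Kendall's tau. Expanding its square gives $nW_{\tau,12}=n\tau_{12}^2-4/9+o_{\P}(1)$. Also, $\tau_{12}$ differs from two thirds of Spearman's rho by $o_{\P}(n^{-1/2})$ \cite{HSS}. By \cite{Z1,Z2}, any two of $\Xi_{12}$, $\Xi_{21}$, and Spearman's rho are asymptotically independent normal variables after scaling by $\sqrt n$. Uniform integrability then gives $\E H^2\to2$.

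Let $\mathcal T$ be the integral operator with kernel $H$. It commutes with right translations of the symmetric group, and it annihilates constants. It also annihilates the sign character for $n\geq6$, because $H(R,\cdot)$ is a combination of indicators of patterns of size at most four. Every other irreducible representation has dimension at least $n-1$. Hence each nonzero eigenvalue of $\mathcal T$ has multiplicity at least $n-1$, and $\tr\mathcal T^4\le(\E H^2)^2/(n-1)$.

Hall's theorem \cite{Hal} states that $\sum_{u<v}H(R_u,R_v)$ is asymptotically normal with variance $p^2\E H^2/2$ if $(\tr\mathcal T^4+p^{-1}\E H^4)/(\E H^2)^2\to0$. We have verified this condition, and the Cram\'er--Wold device gives (ii). \qed

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Proofs in Section \ref{sec:perm}}

\subsubsection{Proof of Lemma \ref{lem:coupling}}

The $j$th exchange maps the permutations satisfying the first $j-1$ constraints onto those satisfying the first $j$. Each image has $n-j+1$ preimages, which proves uniformity.

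The permutations $R_v^\alpha$ and $R_v$ differ only on $I\cup R_v^{-1}(\alpha(I))$. A summand of \eqref{rep} changes only if its pair meets this set and is adjacent in the row ranking, before or after the exchanges. There are boundedly many such pairs, and boundedly many queries find them and evaluate their summands. The centering follows from that of $Y_e$. \qed

\subsubsection{Proof of Proposition \ref{prop:exp}}

For a pattern $\alpha$ put $w_\alpha(R)=\mathbf 1\{R\supset\alpha\}/\P(R\supset\alpha)-1$. A \emph{configuration} $\ba$ assigns a pattern $\alpha_u$ to each vertex of a bounded set $S(\ba)\subset[p]$. Let
\[
w_\ba=\prod_{u\in S(\ba)}w_{\alpha_u}(R_u),\qquad w_\emptyset=1 .
\]
If $g$ is local and $|g|\le1$, then
\begin{equation}\label{atoms}
gw_\ba=\sum_\bb c_\bb w_\bb,\qquad\sum_\bb|c_\bb|\le C .
\end{equation}
Indeed, $w_\ba$ is a signed sum of boundedly many normalized indicators $\mathbf 1_{\mathcal E}/\P(\mathcal E)$, where $\mathcal E$ prescribes patterns at some vertices. Split $\mathcal E$ into events $\mathcal E'$ according to the answers to the queries for $g$. Then $g\mathbf 1_{\mathcal E}/\P(\mathcal E)$ is a combination of the functions $\mathbf 1_{\mathcal E'}/\P(\mathcal E')$, with coefficients bounded by $\P(\mathcal E'\mid\mathcal E)$. Each of these functions has the form $\prod_u(1+w_{\beta_u})$, which proves \eqref{atoms}.

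If $gw_\ba$ is centered in $y$, the terms of \eqref{atoms} with $y\notin S(\bb)$ sum to zero. We always discard them.

Call a pattern \emph{plain} if its image contains neither $1$, nor $n$, nor two consecutive integers. Among the patterns with a given domain, a fraction $O(1/n)$ are not plain. The \emph{score} of a configuration is
\[
\score(\ba)=\sum_{u\in S(\ba)}\big(2+\mathbf 1\{\alpha_u\text{ is plain}\}\big).
\]

\begin{lemma}\label{lem:step}
Let $v\in S(\ba)$, let $\ba'$ be $\ba$ with $v$ removed, and write $D=D^{v,\alpha_v}$. For fixed $j\ge1$ there are expansions $w_{\ba'}D_{e_1}\cdots D_{e_j}=\sum_\bb c(\ee,\bb)w_\bb$ such that
\begin{equation}\label{step}
\begin{gathered}
\max_\ee\sum_\bb|c(\ee,\bb)|\le Cp^{-j},\qquad \sum_{\ee,\bb}|c(\ee,\bb)|\le C,\\
\sum_{\ee,\bb}|c(\ee,\bb)|\,p^{-\score(\bb)/8}\le Cp^{-\score(\ba)/8-j/16}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
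We may assume that each $e_l$ joins $v$ to a vertex $y_l\ne v$. Apply \eqref{atoms} only to the factors that involve $v,y_1,\dots,y_j$. The first two bounds then follow from Lemma \ref{lem:coupling}.

Call $l$ a repeat if $y_l\in S(\ba)\cup\{y_1,\dots,y_{l-1}\}$. There are $O(p^{j-r})$ tuples with $r$ repeats. Such a tuple brings in $j-r$ new vertices, and the product is centered in each new vertex that occurs once. The vertices of $\ba'$ that do not occur keep their patterns. Each repeat affects one vertex, so
\[
\score(\bb)\ge\score(\ba)-3+2(j-r)-3r .
\]
These tuples contribute at most $Cp^{-(\score(\ba)+2j+3r-3)/8}$ to the last sum in \eqref{step}. This is enough unless $j=1$ and $r=0$.

In the remaining case $e$ joins $v$ to a new vertex $y$. The terms with $v\in S(\bb)$ also contain $y$, so their score is at least $\score(\ba)+1$. The other terms sum to $w_{\ba'}g$, where
\[
g=\E[D_e\mid R_y]=\E[Y_e\mid R_v\supset\alpha_v,\ R_y].
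\]
We expand $g$ afresh. Let $I$ be the domain of $\alpha_v$ and $m=|I|$. Relabeling the observations outside $I$ shows that $g$ depends only on $\beta=R_y|_I$. Since $\E g=0$,
\[
g=\sum_{\beta:I\to[n]}\P(R_y\supset\beta)\,g(\beta)\,w_\beta(R_y),\qquad|g(\beta)|\le C/p .
\]

We claim that $|g(\beta)|\le Cp^{-2}$ if both $\alpha_v$ and $\beta$ are plain. Condition the row ranking in \eqref{rep} on a plain pattern with domain $I$. The probability that $i$ and $j$ are adjacent is then
\[
0,\qquad\frac2{n-m},\qquad\text{or}\qquad\pi_0=\frac{2(n-1-2m)}{(n-m)(n-m-1)},
\]
according as two, one, or none of them lie in $I$. We may subtract $\pi_0$ from all these probabilities, because $\sum_{k<l}B(k,l)=0$. What remains is $O(1/n)$ on $O(1)$ pairs, $O(n^{-2})$ on $O(n)$ pairs, and zero elsewhere. Since $|B|\le C/p$, the claim follows.

Thus, apart from coefficients of total size $O(p^{-2})$, terms occur only when $\alpha_v$ is not plain and $\beta$ is plain. Those terms have score $\score(\ba)+1$. The exceptional terms have score at least $\score(\ba)-1$ and carry an extra factor $1/p$. Summing over the $O(p)$ edges proves the last bound.
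\end{proof}

We turn to the proposition. By Lemma \ref{lem:coupling},
\[
\E[w_\ba F(M_t)]=\E\big[w_{\ba'}\{F(M_t+tD)-F(M_t)\}\big].
\]
Apply Taylor's formula with a remainder of order $K$, and then Lemma \ref{lem:step}. Repeat this on every resulting term $\E[w_\bb\partial_\ee F]$ with $\bb\ne\emptyset$ and $|\ee|<K$. The procedure stops after at most $K$ rounds and gives
\begin{equation}\label{iter}
\E[w_\ba F]=\sum_{|\ee|<K}t^{|\ee|}c(\ee,\emptyset)\,\E\partial_\ee F
+\sum_{K\le|\ee|<2K}\sum_\bb t^{|\ee|}c(\ee,\bb)\,\E[w_\bb\partial_\ee F]+\mathcal R .
\end{equation}
The coefficients do not depend on $F$ or $t$. The bounds \eqref{step} multiply under iteration, so they hold for these coefficients with $j=|\ee|$. The term $\mathcal R$ collects the Taylor remainders. Since $\E|w_\bb|\le C$, \eqref{tame} gives $\mathcal R\prec p^{C_0+K/100-K/5}$.

To bound the second sum, let $S=S(\bb)$. By Lemma \ref{lem:coupling}, $\E[w_\bb\partial_\ee F]$ is the expectation of an alternating sum over $S'\subset S$, in which $R_u$ is replaced by $R_u^{\beta_u}$ for $u\in S'$. This replacement changes $Y$ by
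\[
\sum_{u\in S}x_uD^{u,\beta_u}+\sum_{u,v\in S,\ u\ne v}x_ux_v\,c_{uv}\,p^{-1}E_{(u,v)},\qquad x=\mathbf 1_{S'},
\]
where the $c_{uv}$ are bounded and do not depend on $S'$. The alternating sum is the integral of the full mixed derivative over $x\in[0,1]^S$. Every term of that derivative has at least $|S|/2\ge\score(\bb)/6$ directions in some $\mathcal D_m$. Hence, with $k=|\ee|$,
\[
|\E[w_\bb\partial_\ee F]|\prec p^{C_0+k/100-\score(\bb)/30}.
\]
H\"older's inequality and the last two bounds in \eqref{step} give
\[
\sum_{|\ee|=k}\sum_\bb|c(\ee,\bb)|\,p^{-\score(\bb)/30}\le Cp^{-k/60}.
\]
The second sum in \eqref{iter} is therefore $\prec p^{C_0-K/150}$. For large $K$, only the first sum remains, up to $O(p^{-N})$.

For (i), expand $g$ by \eqref{atoms}. Every configuration has score at least $2d$, and \eqref{step} gives the stated bound.

For (ii), note that $Y_e$ is a sum of $n-1$ local functions bounded by $C/p$. It therefore has an expansion of the form \eqref{atoms}. This gives (ii) with coefficients that we still have to identify. For $t=1$ and polynomials $F$ of degree less than $K$, the resulting formula has no error. Neither does the usual cumulant identity. Testing both on monomials of increasing degree shows that the symmetrized coefficients are $\kappa(e,\ee)/k!$. \qed

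\medskip
The identification and \eqref{step} also give, for fixed $k\geq1$,
\begin{equation}\label{kappa}
\max_{|\ee|=k}|\kappa(e,\ee)|\le Cp^{-k},\qquad\sum_{|\ee|=k}|\kappa(e,\ee)|\le Cp^{-k/16}.
\end{equation}

\subsubsection{Proof of Proposition \ref{prop:cum}}

In view of \eqref{kappa}, we need only show that the cumulants $\kappa^\circ$ of each order $q\ge2$ have total size $O(1)$. The diagonal variances contribute $p\cdot p^{-1}$, and the off-diagonal variances of $Y$ and $W$ agree. In all other cases $\kappa^\circ=\kappa$, and we may assume there are no loops.

Consider the multigraph formed by the $q$ edges. The cumulant vanishes if this graph is disconnected. By centering, it also vanishes if some vertex has degree one. There are $O(p^{q-1})$ graphs with fewer than $q$ vertices, and each contributes $O(p^{1-q})$ by \eqref{kappa}. The remaining graphs are cycles of length $q$, for which the cumulant equals the moment. We must show that this moment is $O(p^{-q})$, except when it is the variance of one entry. The alternating four-cycle is the example treated in \cite[Section 2.4]{DHY}.

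Functions on unordered pairs from $[n]$ form the sum of three inequivalent absolutely irreducible representations. These are the constants, the functions $f(k)+f(l)$ with $\sum f=0$, and their orthogonal complement. Their dimensions are $d_0=1$, $d_1=n-1$, and $d_2=n(n-3)/2$. Let $A_l,B_l$ be the corresponding components of $A,B$.

Suppose the cycle has $s$ sources, and hence $s$ sinks. Applying Schur's orthogonality relations at each vertex, \eqref{rep} shows that its moment is
\[
\sum_{l=0}^2d_l^{\,1-q}\,\|A_l\|^{2s}\,\|B_l\|^{2s}\,\langle A_l,B_l\rangle^{q-2s}.
\]
Here $B_0=0$, $\|B\|\le C$, $\|A\|^2=n-1$, and $|\langle A,B\rangle|\le C$. All but two vertices of a path have degree two, which gives $\|A_1\|^2\le2/(n-2)$. It follows that $|\langle A_2,B_2\rangle|\le C$.

The term $l=1$ is $O(n^{1-3q/2})=O(n^{-q})$. The term $l=2$ is $O(n^{2-2q+s})$. Since $s\le q/2$, we have $s\le q-2$ unless $(q,s)=(2,1)$, and that case is the variance. \qed

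\subsubsection{Proof of Corollary \ref{cor}}

Proposition \ref{prop:exp}(ii) and Gaussian integration by parts give, up to errors $O(p^{-N})$,
\begin{align*}
\E[(M_t)_eF]-\frac1p\E\partial_eF&=\sum_{1\le k<K}\frac{t^{k+1}}{k!}\sum_{|\ee|=k}\kappa^\circ(e,\ee)\,\E\partial_\ee F,\\
\frac d{dt}\E F(M_t)&=\sum_{1\le k<K}\frac{t^k}{k!}\sum_e\sum_{|\ee|=k}\kappa^\circ(e,\ee)\,\E\partial_e\partial_\ee F .
\end{align*}
By exchangeability, the edges $e$ in one row or column carry a fraction $1/p$ of the sum in Proposition \ref{prop:cum}. This gives \eqref{stein}. In the second formula, a term with $k\ge60$ is $\prec p^{2-k/16+(k+1)/100}\le p^{-1.1}$. This gives \eqref{comp}. \qed

\subsection{Proofs in Section \ref{sec:res}}

\subsubsection{Proof of Lemma \ref{lem:deriv}}

Let $\|D\|_*$ be the trace norm of $|G|^{1/2}\mathcal H(D)|G|^{1/2}$. The definition of $\Lambda_m$ gives
\[
\|E_e\|_*+\|\ii E_e\|_*\prec\lambda,\qquad\sup_{D\in\mathcal D_m}\|D\|_*\prec\lambda p^{-1/4}.
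\]
By a Neumann series, with overwhelming probability the resolvent at each $M_t+D$, $D\in\mathcal D_m$, has the form $|G|^{1/2}T|G|^{1/2}$ with $\|T\|\le2$. Now differentiate using $\nabla U[D]=\tr G\mathcal H(D)$ and $\nabla G[D]=-G\mathcal H(D)G$. A derivative in directions $D_1,\dots,D_j$ is bounded by $C\prod_i\|D_i\|_*$ for $U$. The same bound holds for $\mathcal N$, since $\eta\|G\|\le1$. For an entry of $G$ there is one more factor $\Lambda_m$. \qed

\subsubsection{Proof of Proposition \ref{prop:res}}

Bounds that are uniform in $(z,\eta)$ hold simultaneously, by a net argument and polynomial Lipschitz continuity. We also use
\begin{equation}\label{mono}
|G(z,\eta)|\le(\eta'/\eta)\,|G(z,\eta')|,\qquad\eta\le\eta'.
\end{equation}
At $\eta=1$ we have $\Lambda_m\le C$. Fix a small $\varepsilon>0$ and $\eta_0\ge p^{-1+200\varepsilon}$. Suppose that $\Lambda_m\prec1$ for all $m$ and all $\eta\ge p^\varepsilon\eta_0$. We prove the same for $\eta\in[\eta_0,1]$. By \eqref{mono}, $\Lambda_m\prec\lambda:=p^\varepsilon$ in this range. Hence polynomials of bounded degree in the entries of $G$ and $\overline G$ are tame.

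\paragraph{Step 1: a self-consistent equation.}
Put $Z=\mathcal H(zI_p)$. Both diagonal blocks of $G$ have normalized trace $\ii(\nu-\eta)$, for a real number $\nu>\eta$. Define
\[
\mathcal E=\mathcal H(M)G+\ii(\nu-\eta)G=I+(Z+\ii\nu)G,\qquad X=\frac{\mathcal E_{ab}}{1+|z|}.
\]
The second expression for $\mathcal E$ shows that $X$ is tame and $\partial_\ee X\prec\lambda^{|\ee|+2}$. We claim that
\begin{equation}\label{Xbound}
X\prec\omega:=\lambda^3(p\eta)^{-1/40}.
\end{equation}

Take $a\le p$; the other case uses columns in the same way. In $\E|X|^{2q}$ write $(\mathcal H(M)G)_{ab}=\sum_cM_{ac}G_{\hat cb}$ in one factor. Apply \eqref{stein} with $F_c=G_{\hat cb}X^{q-1}\overline X^q$. We have
\[
\frac1p\sum_c\partial_{ac}G_{\hat cb}=-\ii(\nu-\eta)G_{ab}-\frac1p\sum_cG_{\hat ca}G_{\hat cb}.
\]
The first term cancels the other part of $\mathcal E_{ab}$. The second is $\prec\lambda/(p\eta)\le\omega$, since $\eta G^*G=\Im G$. When $\partial_{ac}$ falls on $X$ or $\overline X$, it produces a factor
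\[
\lambda^3p^{-1}\sum_c|G_{\hat cb}|\prec\lambda^4(p\eta)^{-1/2}\le\omega^2 .
\]
In the error term of \eqref{stein}, we use $p^{-1}\wedge p^{1-k/16}\le p^{-(k+1)/40}$ and
\[
\partial_\ee F_c\prec\lambda^{3k+1}\sum_{j\le k\wedge(2q-1)}|X|^{2q-1-j},\qquad k=|\ee|.
\]
Altogether $\E|X|^{2q}\prec\sum_{j=1}^{2q}\omega^j\,\E|X|^{2q-j}$. Young's and Markov's inequalities give \eqref{Xbound}.

\paragraph{Step 2: stability.}
Enlarge $\omega$ by an arbitrarily small power of $p$. We may then assume that $|\mathcal E_{ab}|\le(1+|z|)\omega$ at all scales between $\eta$ and $1$, with $\omega=o(1)$. Put $r^2=|z|^2+\nu^2$. Solving for $G$ and taking the trace gives
\begin{equation}\label{stab}
G=r^{-2}(\ii\nu-Z)(I-\mathcal E),\qquad|\nu-\eta-\nu r^{-2}|\le2(1+|z|)\,\omega/r .
\end{equation}

We claim that $r^2\ge1-2\sqrt\omega$. This is clear unless $|z|^2<1-2\sqrt\omega$. In that case, $r^2=1-\sqrt\omega$ is impossible at every scale between $\eta$ and $1$. It would give $\nu\ge\omega^{1/4}$, and the left side of the inequality in \eqref{stab} would be at least $\omega^{3/4}$. Since $r\ge1$ at scale one, the claim follows by continuity.

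Now \eqref{stab} gives
\begin{equation}\label{stab2}
G_{ab}=r^{-2}(\ii\nu-Z)_{ab}+O(\omega)=O(1),\qquad\nu(1-r^{-2})\le\eta+C\omega .
\end{equation}

\paragraph{Step 3: the random directions.}
Let $\delta$ be row $v$ or column $v$ of $D^{v,\alpha}$. Expand $\E|\delta^\top G\delta|^{2q}$ as a sum of terms $\E[\delta_{y_1}\cdots\delta_{y_{4q}}F]$. Here $F$ is a product of entries of $G$ and $\overline G$, and all its derivatives $\partial_\ee F$ are $\prec1$ by Step 2.

There are $O(p^{4q-j})$ tuples with $4q-j$ distinct indices. For each of them, the product of the $\delta$'s is local, is bounded by $Cp^{-4q}$, and is centered in at least $(4q-2j)_+$ vertices. Proposition \ref{prop:exp}(i) gives
\[
\E|\delta^\top G\delta|^{2q}\prec\sum_jp^{-j-(4q-2j)_+/4}\le Cp^{-q}.
\]
Thus $\delta^\top G\delta\prec p^{-1/2}$. By the spectral theorem,
\[
|G(z,\eta)|\le C+C\sum_{j\ge0:\,2^j\eta\le1}\Im G(z,2^j\eta).
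\]
Hence $\Lambda_m\prec1$ for $\eta\ge\eta_0$, which closes the induction.

After finitely many steps we reach $\eta=p^{-1+200\varepsilon}$. Since $\varepsilon$ is arbitrary, \eqref{mono} yields \eqref{Lambda}.

Finally, repeat Steps 1 and 2 with $\lambda=1$. The inequality in \eqref{stab2} gives $\nu\le2$. It also gives $\nu^3\le C(\eta+\omega)$ when $|z|\ge1$, and $(r^2-1)_+^{3/2}\le C(\eta+\omega)$ when $|z|\le1$. Together with the lower bound on $r$, this shows $r^2-1\prec\psi$ for $|z|\le1+Cp^{-1/2}$. The formula for $G_{ab}$ in \eqref{stab2} now proves \eqref{weaklaw}. \qed

\subsubsection{Proof of Proposition \ref{prop:vanish}}

By \eqref{Lambda} and Lemma \ref{lem:deriv}, $F$ is tame with $C_0=0$, and its derivatives of order $k$ are $\prec p^{2k\varepsilon_0}$. By \eqref{comp}, it suffices to prove the first assertion.

Regard $F$ as a function of a complex matrix. Let $\partial^+_{ab}$ and $\partial^-_{ab}$ be the Wirtinger derivatives in $M_{ab}$ and $\overline M_{ab}$. Then
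\[
\partial_{ab}=\partial_{ab}^++\partial_{ab}^-,\qquad\partial^+_{ab}U=G_{\hat ba},\qquad\partial^-_{ab}U=G_{a\hat b}.
\]
For a polynomial $P$ in these operators, put $\langle P\rangle=\E[(PF)(M_t)]$. Each $PF$ is tame, and only degrees up to $62$ will occur. Write $z_0^+=z_0$ and $z_0^-=\bar z_0$. The symbol $\approx$ means that the difference is $\prec p^{-1/1200+C\varepsilon_0}$, with $C$ absolute.

The value $\langle P\rangle$ is invariant under relabeling the indices. We write $*$ for an index that occurs nowhere else in an expression. Up to $\approx$, it can be replaced by an average over $[p]$.

\paragraph{Step 1: row operations.}
The equation defining $G$ gives
\[
\sum_b(M-z_0)_{cb}\,\partial^+_{ab}U=\delta_{ca}+\ii\eta G_{ca}+(z-z_0)G_{\hat ca}.
\]
The constant $\delta_{ca}$ disappears from each $L_i$, because $\sum_j\int\chi_j=0$. Hence $\sum_b(M-z_0)_{cb}\partial^+_{ab}F$ and its derivatives are $\prec p^{-1/2+C\varepsilon_0}$. Apply a monomial $P$, take expectations, and use \eqref{stein}. Together with the conjugate identity, this gives, for $s=\pm$,
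\begin{equation}\label{W1}
\langle P\,\partial_{c*}\partial^s_{a*}\rangle\approx z_0^s\,\langle P\,\partial^s_{ac}\rangle-\langle P'\rangle .
\end{equation}
Here $P'$ is the sum over all ways of replacing one factor $\partial^s_{cb}$ of $P$ by $\partial^s_{ab}$. In particular $P'=0$ if $c$ is not a row index in $P$.

\paragraph{Step 2: rotations.}
For real orthogonal $O$ we have $F(OMO^\top)=F(M)$. Infinitesimally, with $M^+=M$, $M^-=\overline M$, and $a\ne c$,
\[
\sum_{s=\pm}\sum_b\big(M^s_{cb}\partial^s_{ab}-M^s_{ab}\partial^s_{cb}+M^s_{bc}\partial^s_{ba}-M^s_{ba}\partial^s_{bc}\big)F=0 .
\]
Apply $P$ and take expectations. By \eqref{stein}, the terms in which all of $P$ falls on $F$ cancel in pairs. The remaining terms give
\begin{equation}\label{W2}
\langle P_{c\to a}\rangle\approx\langle P_{a\to c}\rangle,
\end{equation}
where $P_{c\to a}$ is the sum over all ways of replacing one occurrence of the index $c$ by $a$.

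\paragraph{Step 3: contracting a row index with a column index.}
We claim that, for $s,s'=\pm$,
\begin{equation}\label{W3}
\langle P\,\partial^s_{**}\rangle\approx0,\qquad
\langle P\,\partial^s_{a*}\partial^{s'}_{*b}\rangle\approx\mathbf 1\{s=s'\}\,z_0^{-s}\,\langle P\,\partial^s_{ab}\rangle .
\end{equation}

Call the following two kinds of expression \emph{small factors}. The first is $\mathfrak m(z,\eta)+\bar z_0$, or its conjugate $p^{-1}\sum_cG_{c\hat c}+z_0$. The second is an average over $c\in[p]$ of a product of two resolvent entries, one with index $\hat c$ and the other with index $c$. We have
\[
\partial^+_{cc}U=G_{\hat cc},\qquad\partial^+_{ac}\partial^+_{cb}U=-G_{\hat ba}G_{\hat cc},\qquad\partial^+_{ac}\partial^-_{cb}U=-G_{ca}G_{\hat c\hat b}.
\]
After averaging over $*$, these formulas and their conjugates show that every term in the differences in \eqref{W3} contains a small factor when $P=1$. Differentiation preserves this property. All other factors are $\prec p^{C\varepsilon_0}$. It therefore suffices to bound the small factors in $L^1$ over the integration variables $\zeta$.

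Let $\eta_*=p^{-9/10}$, and let $\mathbf u_i,\mathbf v_i$ be the left and right singular vectors of $M-z$. Direct differentiation gives
\begin{equation}\label{theta}
\Theta(z):=\sum_{i,j}\frac{\eta_*^4\,|\langle\mathbf u_i,\mathbf v_j\rangle|^2}{(s_i^2+\eta_*^2)(s_j^2+\eta_*^2)}
=\eta_*^2\,\partial_z\partial_{\bar z}U(z,\eta_*)=-p\eta_*^2\,\partial_{\bar z}\mathfrak m(z,\eta_*).
\end{equation}
These identities hold for any positive value of $\eta_*$. Integrate by parts against a smooth cutoff in $\zeta$ and use $\mathfrak m(z,\eta_*)\prec1$. On bounded sets this yields
\[
\int\Theta\,d^2\zeta\prec p^{3/2}\eta_*^2=p^{-3/10}.
\]

For the first kind of small factor, the singular value decomposition and Cauchy--Schwarz give
\[
|\mathfrak m(z,\eta)-\mathfrak m(z,\eta_*)|
\le\frac1p\sum_i\frac{s_i\,\eta_*^2\,|\langle\mathbf u_i,\mathbf v_i\rangle|}{(s_i^2+\eta^2)(s_i^2+\eta_*^2)}
\le\frac1p\Big(\sum_i\frac{\Theta(z)}{s_i^2+\eta^2}\Big)^{1/2}\prec p^{\varepsilon_0}\,\Theta(z)^{1/2}.
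\]
By \eqref{weaklaw}, $\mathfrak m(z,\eta_*)+\bar z_0\prec p^{-1/1200}$. This gives the required bound.

For the second kind, note that $G(z,\eta)^\top=G(\bar z,\eta)$ for real $M$. The factor therefore equals
\[
p^{-1}\big(G(z_1,\eta)\,\Pi\,G(z_2,\eta')\big)_{xy},\qquad\Pi=\begin{pmatrix}0&0\\I_p&0\end{pmatrix},
\]
where each of $z_1,z_2$ is an integration point or its conjugate. Let $\mathcal P_k$ be the spectral projection of $\mathcal H(M-z_k)$ on $[-\eta_*,\eta_*]$. It is block diagonal, with blocks $\mathcal P_k^L$ and $\mathcal P_k^R$.

A row or column of either resolvent has squared norm $\prec p^{1+2\varepsilon_0}$. Its part outside $\mathcal P_k$ has squared norm $\prec p^{\varepsilon_0}/\eta_*$. So the factor is
\[
\prec p^{2\varepsilon_0}\big(\|\mathcal P_2^L\mathcal P_1^R\|+p^{-1/20}\big).
\]
If $z_1$ and $z_2$ are the same variable, we use $\|\mathcal P_1^L\mathcal P_1^R\|\le2\Theta(z_1)^{1/2}$. Otherwise we use
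\[
|z_1-z_2|\,\|\mathcal P_2^L\mathcal P_1^R\|=\big\|\mathcal P_2^L\{(M-z_2)-(M-z_1)\}\mathcal P_1^R\big\|\le2\eta_* .
\]
The set where $|z_1-z_2|\le p^{-7/10}$ has measure $O(p^{-1/5})$ in the $\zeta$ variables, also when $z_2=\bar z_1$. Off this set the norm is $O(p^{-1/5})$. This proves \eqref{W3}.

\paragraph{Step 4: induction on the degree.}
Fix $\varepsilon_0$ and $c>0$ so small that all errors in \eqref{W1}--\eqref{W3} are $O(p^{-2c})$.

Suppose first that $|\Im z_0|\ge p^{-c}$. Let $d$ be a new index, and apply \eqref{W1} to $P\partial^s_{bd}$ with row $d$. This gives
\[
\langle P\,\partial^s_{bd}\partial_{d*}\partial^s_{a*}\rangle\approx z_0^s\,\langle P\,\partial^s_{bd}\partial^s_{ad}\rangle .
\]
Contracting $d$ by \eqref{W3} shows that the left side is also $\approx z_0^{-s}\langle P\,\partial^s_{b*}\partial^s_{a*}\rangle$. Dividing by $z_0-\bar z_0$, we get
\begin{equation}\label{W4}
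\langle P\,\partial^s_{b*}\partial^s_{a*}\rangle=O(p^{-c}).
\end{equation}

We show by induction that $\langle Q\rangle=O(p^{-c})$ for every monomial $Q$ in the $\partial^\pm$ of degree between $1$ and $60$. Mark one column index $a$ in $Q$, and obtain $P$ by replacing that occurrence by a new index $*$. Then \eqref{W2} reads $\langle Q\rangle\approx\langle P_{a\to*}\rangle$. In each monomial on the right, $*$ occurs exactly twice, and at least once as a column index. There are three cases.
\begin{enumerate}
\item[(a)] The monomial contains $\partial^s_{**}$. It is negligible by \eqref{W3}.
\item[(b)] It contains $\partial^s_{b*}\partial^{s'}_{*d}$. By \eqref{W3}, it is negligible or reduces to a monomial of smaller positive degree.
\item[(c)] It contains $\partial^{s'}_{b*}\partial^s_{d*}$. If $s'=s$, use \eqref{W4}. Otherwise, \eqref{W4} allows us to replace $\partial^{s'}_{b*}$ by $\partial_{b*}$. Then \eqref{W1} reduces it to monomials of smaller positive degree. No constant appears, because $P'=0$ when $P=1$.
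\end{enumerate}
This completes the induction.

Suppose next that $|\Im z_0|<p^{-c}$. Replace $z_0^\pm$ by $\Re z_0$ in \eqref{W1} and \eqref{W3}. The error is $\prec p^{-c+C\varepsilon_0}$, which is $O(p^{-c/2})$ after decreasing $\varepsilon_0$. Summing over the signs turns \eqref{W1}--\eqref{W3} into identities in the real derivatives $\partial_{ab}$ alone. The same induction applies, with \eqref{W1} used directly in case (c). The proposition follows with $c/2$ in place of $c$.

Finally, suppose that each $L_i$ is $U(0,\eta)-U(0,\eta')$. Step 1 holds with $z_0=0$. Now $F(MO)=F(M)$, so \eqref{W2} holds with only column indices being replaced. In the induction over real derivatives only case (c) occurs, and Step 3 is not needed. \qed

\subsection{Proof in Section \ref{sec:gin}}

\subsubsection{Proof of Lemma \ref{lem:small}}

Write $Z=\sqrt p\,z=x+\ii y$. Let $g$ be the first row of $\sqrt p\,W$, and let $V$ consist of the other rows. Let $I'$ be $I_p$ without its first row, and let $\mathbf n$ be a unit null vector of $V-ZI'$. It is independent of $g$, and with $e_1$ the first coordinate vector,
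\[
\|(W-z)^{-1}e_1\|=\sqrt p\,/\,|g\mathbf n-Z\mathbf n_1| .
\]
A uniform real unit vector has inner product at least $c/\sqrt p$ in modulus with any given complex unit vector, with probability at least $1/2$. By orthogonal invariance, it follows that
\begin{equation}\label{sst}
\P(\smin(W-z)\le s)\le2\,\P\big(|g\mathbf n-Z\mathbf n_1|\le Cps\big).
\end{equation}
Given $\mathbf n$, the real or the imaginary part of $g\mathbf n$ has variance at least $1/2$. This proves the first claim.

For the second claim, note that $g\mathbf n\prec1$. By \eqref{sst}, it suffices to bound $\P(|\mathbf n_1|\le u)$ for $u=Cp^{-2/5}$. We compute the law of $\mathbf n$ by the Kac--Rice formula \cite{AW}. Give complex projective space its standard volume, of total mass $\pi^{p-1}/(p-1)!$. The density of $\mathbf n$ is then the density of $V\mathbf n$ at $ZI'\mathbf n$, multiplied by
\[
\mathcal J=\E\big[\,|\det(V-ZI')|_{\mathbf n^\perp}|^2\ \big|\ V\mathbf n=ZI'\mathbf n\big].
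\]
Since $y\neq0$, almost surely $\mathbf n$ is not a multiple of a real vector. On that set the Gaussian vector $V\mathbf n$ is nondegenerate, as the formula requires.

\paragraph{Coordinates.}
Up to a phase, write $\mathbf n=\cos\theta\,\mathbf a+\ii\sin\theta\,\mathbf b$, with $\mathbf a,\mathbf b$ real and orthonormal and $0<\theta\le\pi/4$. Under the normalized volume, $(\mathbf a,\mathbf b)$ is a uniform frame independent of $\theta$. The vector $h=(\mathbf a_1,\mathbf b_1)$ has density $\frac{p-2}{2\pi}(1-|h|^2)^{(p-4)/2}$. By the eigenvalue density of a $2\times2$ Wishart matrix, $w=\cos2\theta$ has density $(p-1)w(1-w^2)^{(p-3)/2}$. Put
\[
T=\begin{pmatrix}x&y\cot\theta\\-y\tan\theta&x\end{pmatrix},\qquad\xi=|y|(\cot\theta-\tan\theta).
\]
Then
\[
\|T\|_{\mathrm F}^2=2|Z|^2+\xi^2,\qquad\frac{w\,dw}{1-w^2}=\frac{\xi\,d\xi}{\xi^2+4y^2}.
\]
The condition $V\mathbf n=ZI'\mathbf n$ reads $V[\mathbf a,\mathbf b]=I'[\mathbf a,\mathbf b]T$. The corresponding density is
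\[
\pi^{1-p}(1-w^2)^{(1-p)/2}\exp\big(-|Z|^2-\xi^2/2+|hT|^2/2\big).
\]

\paragraph{The determinant.}
The matrix $T-Z$ has rank one and Frobenius norm $(\xi^2+4y^2)^{1/2}$. Under the conditioning, $V-ZI'$ therefore maps the unit vector orthogonal to $\mathbf n$ in $\operatorname{span}(\mathbf a,\mathbf b)$ to $(\xi^2+4y^2)^{1/2}I'\bar{\mathbf n}$, up to a phase. On $\{\mathbf a,\mathbf b\}^\perp$ the matrix $V$ is unconditioned.

A determinant is affine in each entry, so its second absolute moment is unchanged if these free Gaussian entries are made complex. Projecting away from $I'\bar{\mathbf n}$ gives
\[
\mathcal J\le(\xi^2+4y^2)\,\E|\det(V'-ZS)|^2 .
\]
Here $V'$ is a standard complex Gaussian matrix of order $p-2$, and $S$ represents the orthogonal projection from $\{\mathbf a,\mathbf b\}^\perp$ to $\{e_1,\bar{\mathbf n}\}^\perp$. All singular values of $S$ equal one, except for one whose square is $1-(1-|h|^2)/(1-|\mathbf n_1|^2)\le|h|^2$. Expansion in minors gives
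\[
\E|\det(V'-ZS)|^2\le(p-3)!\sum_{j=0}^{p-2}\frac{|Z|^{2j}}{j!}\,\big(p-2-j+j|h|^2\big).
\]
Multiplying the factors and using \eqref{chernoff}, we find that the joint density of $(\xi,h)$ is at most
\[
p^{-1/2+o(1)}\,\big(\sqrt p+p|h|^2\big)\,\xi\,e^{-\xi^2/2+|hT|^2/2}\,(1-|h|^2)^{(p-4)/2}.
\]

\paragraph{Conclusion.}
On the event $|\mathbf n_1|\le u$ we have $|h_1|\le\sqrt2\,u$. Hence
\[
|hT|^2\le|Z|^2|h|^2+\xi^2h_1^2+4|Z|\,\xi\,|h_1||h|\le(|Z|^2+Cp^{1/5})|h|^2+\xi^2/2 .
\]
Put $v=\sqrt p\,|h|^2$. By \eqref{annulus} and the inequality $\log(1-t)\le-t-t^2/2$, the density on this event is at most
\[
p^{o(1)}\,\xi e^{-\xi^2/4}\,(1+v)\exp\Big(\frac{1+o(1)}2\,v\sqrt{\log p}-\frac{1-o(1)}4\,v^2\Big)\le p^{1/4+o(1)}\,\xi e^{-\xi^2/4}.
\]
For given $\xi$, the event confines $h$ to an ellipse of area
\[
\pi u^2(\cot\theta+\tan\theta)\le\pi u^2(2+\xi/|y|).
\]
Integration gives $\P(|\mathbf n_1|\le u)\le p^{1/4-4/5+o(1)}(1+1/|y|)$, as claimed. \qed

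\end{document}
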